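\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\W}[4]{W\!\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[The Andrews--Baxter--Forrester Models]
{Free Energy and Ground States of the Andrews--Baxter--Forrester Models in All Four Regimes, and the Exact Gap in the Disordered Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The free energy of the restricted solid-on-solid models of Andrews, Baxter and Forrester was found from inversion relations, under analyticity assumptions. We prove the formula for any number of heights and any temperature, in all four regimes. Off criticality we determine the number of asymptotically degenerate leading eigenvalues of the row-to-row transfer matrix and show that a gap separates them from the rest of the spectrum. In the disordered regime I we compute the gap exactly. Its critical exponent is $r/(2r-4)$, as predicted for the $\Z_{r-2}$ parafermion transition.
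\end{abstract}

\maketitle

\section{Introduction}

We consider two problems about the restricted solid-on-solid models of \cite{ABF}. One is to justify the formula for their free energy. The other is to describe the top of the spectrum of their transfer matrices.

Fix an integer $r\geq 4$ and set $k=r-2$, $\la=\pi/r$. For $-1<t<1$ let
\[
h(u)=\sin u\prod_{n\geq1}(1-2t^n\cos 2u+t^{2n}).
\]
The sites of the square lattice carry heights from $\{1,\dots,r-1\}$, and adjacent heights differ by $1$. The nonzero face weights are
\begin{gather}
\W{a\pm1}{a}{a}{a\mp1}=\frac{h(\la-u)}{h(\la)},\qquad
\W{a}{a\pm1}{a\pm1}{a}=\frac{h(a\la\pm u)}{h(a\la)},\notag\\
\W{a}{a\pm1}{a\mp1}{a}=
\frac{\sqrt{h(a\la-\la)h(a\la+\la)}}{h(a\la)}\,\frac{h(u)}{h(\la)}.
\label{weights}
\end{gather}
We refer to them, in this order, as faces of the first, second and third type. Let $N$ be even. A \emph{row} is a sequence $(a_i)_{i\in\Z/N\Z}$ of heights with $|a_i-a_{i+1}|=1$. The transfer matrix acts on the space with the rows as an orthonormal basis:
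\[
\langle a|T(u)|b\rangle=\prod_{i}\W{b_i}{b_{i+1}}{a_i}{a_{i+1}}.
\]
The model is critical at $t=0$. There are four off-critical regimes. In each of them $u$ is real and lies strictly between $0$ and a number $\mu$:
\[
\begin{array}{c|c|c|c|c}
\text{regime}&t&\mu&d&\nu\\ \hline
\mathrm{I}&t<0&\la-\pi/2&2&r/(2r-4)\\
\mathrm{II}&t>0&\la-\pi/2&2r-4&r/(2r-4)\\
\mathrm{III}&t>0&\la&2r-4&r/4\\
\mathrm{IV}&t<0&\la&2r-6&r/2
\end{array}
\]
The numbers $d,\nu$ will appear in Theorem \ref{thm-2}.

Let $S$ be the closed strip between the lines $\Re u=0$ and $\Re u=\mu$. Let $K$ be the harmonic function of polynomial growth on $S$ which equals $\log|h(\la-u)/h(\la)|$ on the first line and $\log|h(u)/h(\la)|$ on the second. For real $u$ and $\theta=\pi u/\mu$,
\begin{equation}\label{K}
K(u)=\frac{\sin\theta}{2|\mu|}\int_\R
\left(\frac{\log|h(\la+iy)/h(\la)|}{\cosh(\pi y/\mu)-\cos\theta}
+\frac{\log|h(\mu+iy)/h(\la)|}{\cosh(\pi y/\mu)+\cos\theta}\right)dy .
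\end{equation}
The analytic continuation $\kappa$ of $e^{K}$ from the real interval has no zeros in $S$ and solves the inversion relations
\[
\kappa(u)\kappa(-u)=\frac{h(\la-u)h(\la+u)}{h(\la)^2},\qquad
\kappa(u)\kappa(2\mu-u)=\frac{h(u)h(2\mu-u)}{h(\la)^2}.
\]
It is the partition function per site predicted in \cite{ABF}. Series and product forms of it are given in \cite{OP, JKOPS}.

The inversion relation method \cite{S, B2} assumes that the largest eigenvalue has no zeros in $S$ and that certain terms of the functional relations can be dropped. The case $r=4$ is the Ising model \cite{O}. The case $r=5$ is the generalized hard hexagon model \cite{B1}, whose eigenvalues were studied in \cite{BP} by continuation from the limit $|t|\to1$. For general $r$, the critical points were interpreted in \cite{H}, and excitations were computed from the string hypothesis in \cite{BR2}. Correlation lengths in regimes III and IV were computed in \cite{OP}, with the positions of zeros supported by numerical evidence. A rigorous treatment of the free energy is available for the six-vertex model, see \cite{DKKMT}. We know of no published proof of the following statements for general $r$.

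Let $\Lambda_{\max}(u)$ be the spectral radius of $T(u)$. For $0<|u|<\la$ the weights are positive up to a gauge transformation, so they define a statistical model.

\begin{thm}\label{thm-1}
Let $-1<t<1$ and $0<|u|<\la$, $u\in\R$. Take $\mu=\la$ if $u>0$ and $\mu=\la-\pi/2$ if $u<0$. Then
\[
\lim_{N\to\infty,\ N\ \mathrm{even}}\frac1N\log\Lambda_{\max}(u)=K(u).
\]
\end{thm}

\begin{thm}\label{thm-2}
Fix $(u,t)$ in one of the four regimes. In regime II assume that $2k$ divides $N$. There is $c>0$ such that, for large $N$, exactly $d$ eigenvalues of $T(u)$, counted with multiplicity, satisfy
\[
\log|\Lambda|=NK(u)+O(e^{-cN}).
\]
All other eigenvalues satisfy $\log|\Lambda|\leq NK(u)-c_0|t|^\nu$, where $c_0>0$ depends only on $r$ and $u$.
\end{thm}

The two leading eigenvalues in regime I differ only by a sign, which comes from the parity of the heights. In this regime we find the gap exactly. Number the eigenvalues so that $|\Lambda^{(1)}|\geq|\Lambda^{(2)}|\geq\cdots$.

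\begin{thm}\label{thm-3}
Let $r\geq5$ and let $(u,t)$ be in regime I. Set $\theta=\pi u/\mu$ and $\beta=-\frac rk\log|t|$. As $N\to\infty$, the gap $\log|\Lambda^{(1)}/\Lambda^{(3)}|$ converges to
\begin{equation}\label{gamma}
\gamma=\min_{s\in\R}\ \sum_{l\in\Z}\frac{(-1)^l}{2}
\log\frac{\cosh(s+l\beta)-(-1)^l\cos(\theta+\pi/k)}
{\cosh(s+l\beta)-(-1)^l\cos(\theta-\pi/k)} .
\end{equation}
In particular, $\gamma\sim 4\sin\theta\,\sin(\pi/k)\,|t|^{r/(2r-4)}$ as $t\to0$.
\end{thm}

In the other three regimes we prove only the lower bound for the gap stated in Theorem \ref{thm-2}.

From the theory of these models we use the commutativity of the transfer matrices and the fusion hierarchy \cite{BR1, KP}. We show that the hierarchy and the maximum principle bound \emph{every} eigenvalue. The bound produces vertical strips in which no eigenvalue vanishes. The number of zeros between two such strips is therefore independent of the temperature, and it can be computed as $|t|\to1$. The plan of following zeros from that limit is the one of \cite{BP}. The smallness of the neglected term in the inversion identity, and the enumeration of bands by domain walls, appear heuristically in \cite{OP}.

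Section \ref{sec-T} recalls the functional relations. In Section \ref{sec-zeros} we construct the strips without zeros, and in Section \ref{sec-count} we count the eigenvalues with a given number of zeros. Theorems \ref{thm-1} and \ref{thm-2} are proved in Section \ref{sec-free}, and Theorem \ref{thm-3} in Section \ref{sec-gap}.

\section{Transfer matrices, functional relations}\label{sec-T}

\subsection{Theta functions}
Unless stated otherwise, $t\neq0$. Write $|t|=e^{-2\dl}$ and set
\[
(\tau,\ell,L)=(i\dl,\ \pi,\ \dl)\quad\text{if } t>0,\qquad
(\tau,\ell,L)=(\tfrac\pi2+i\dl,\ \tfrac\pi2,\ 2\dl)\quad\text{if } t<0 .
\]
Thus $\ell L=\pi\dl$. The function $h$ is odd, real on $\R$ and positive on $(0,\pi)$. It has multipliers $-1$ and $-e^{-i\tau-2iu}$ under the shifts by $\pi$ and $\tau$. Its zeros form the lattice $\pi\Z+\tau\Z$, so they lie on the lines $\Re u\in\ell\Z$. Comparing multipliers, we get
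\begin{equation}\label{gauss}
h(u)=C_t\sum_{n\in\Z+1/2}\operatorname{sgn}(\sin n\ell)\,e^{-(u-n\ell)^2/\dl}.
\end{equation}

Let $E$ be the $\ell$-periodic function with $E(x)=|x|(\ell-|x|)$ for $|x|\leq\ell$, and let $A=C_te^{-\ell^2/4\dl}$. If $x\in\R$ has distance $\rho>0$ from $\ell\Z$, then as $\dl\to0$
\begin{equation}\label{asym}
|h(x)|=Ae^{E(x)/\dl}\bigl(1+O(e^{-2\ell\rho/\dl})\bigr),\qquad
\dl\,\frac{h'(x)}{h(x)}\to E'(x).
\end{equation}
Also $h'(0)\sim2A\ell/\dl$. For $t<0$ we have $h(\pi/2)\sim2A$ and $h'(\pi/2)=0$.

Set $\phi(v)=(h(v)/h(\la))^N$. Let $\Theta$ be the space of entire functions with the same multipliers as $\phi$. For $F\in\Theta$, the function $\tilde F(v)=e^{Nv^2/\dl}F(v)$ has period $iL$. \emph{Zeros are always counted with multiplicity and modulo $iL$.} A nonzero $F\in\Theta$ has $N$ zeros in a half-open vertical strip of width $\ell$.

Suppose also that $F(-\bar v)=\overline{F(v)}$. Then the mean of $\log|\tilde F|$ on the line $\Re v=x$ is even in $x$. By Jensen's formula it is piecewise linear, and its slope at $x>0$ is
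\begin{equation}\label{jensen}
\frac\pi L\,\#\{\text{zeros of $F$ with }|\Re v|<x\}.
\end{equation}

\subsection{Transfer matrices}\label{sec-tm}
The matrices $T(u)$ commute \cite{ABF}, and $T(0)$ is the cyclic shift. Reflection of a face with corners $\left(\begin{smallmatrix}d&c\\a&b\end{smallmatrix}\right)$ in a horizontal line, combined with $u\mapsto\la-u$, changes its weight by the factor $(h(b\la)h(d\la)/h(a\la)h(c\la))^{1/2}$. These factors cancel along a row. Hence $T(u)^*=T(\la-\bar u)$, and the $T(u)$ have a common orthonormal eigenbasis.

From now on an \emph{eigenvalue} is the entire function $\Lambda(u)$ attached to a vector of this basis. We have $\Lambda(0)^N=1$. By compactness of the unitary group, the multiset of eigenvalues depends continuously on $t$, in the topology of locally uniform convergence.

Each face weight is a constant multiple of $h(u-\xi)$, where
\begin{equation}\label{xi}
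\xi=\tfrac\la2+\tfrac\la4\,(b^2+d^2-a^2-c^2).
\end{equation}
The sum of the numbers $\xi$ along a row is $N\la/2$. Thus $T_1(v)=\Lambda(v+\la/2)$ belongs to $\Theta$, and $T_1(-\bar v)=\overline{T_1(v)}$.

For $0<u<\la$ all weights \eqref{weights} are positive. For $-\la<u<0$ only those of the third type are negative, and conjugation of $T(u)$ by the diagonal matrix $i^{a_1+\dots+a_N}$ removes the signs. In both cases $T(u)^2$ has positive diagonal. By the Perron--Frobenius theorem, the torus partition function satisfies $(\operatorname{tr}T(u)^{M})^{1/M}\to\Lambda_{\max}(u)$ as $M\to\infty$ through even integers.

\subsection{The fusion hierarchy}
Fix an eigenvalue and set $T_0=\phi$. Define $T_2,\dots,T_{k+1}$ by
\begin{multline}\label{hier}
\phi(v+\tfrac{j-1}2\la)\,T_{j+1}(v)\\
=T_j(v-\tfrac\la2)\,T_1(v+\tfrac j2\la)-\phi(v+\tfrac{j+1}2\la)\,T_{j-1}(v-\la).
\end{multline}

\begin{thm}[\cite{BR1, KP}]\label{fusion}
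The functions $T_2,\dots,T_{k+1}$ are entire, and $T_{k+1}=0$.
\end{thm}

Up to shifts of the argument, these are the eigenvalues of the transfer matrices built from the fused weights of \cite{DJMO}. For the elliptic case see also \cite[Section 1.2]{PN}.

Write $F^\pm(v)=F(v\pm\la/2)$ and $f_j(v)=\phi(v+\frac{j+1}2\la)\,\phi(v-\frac{j+1}2\la)$. The following consequences are standard, cf.\ \cite{KP}.

\begin{corollary}\label{cor-T}
${}$
\begin{enumerate}
\item[I.] For $0\leq j\leq k$, we have $T_j\in\Theta$ and $T_j(-\bar v)=\overline{T_j(v)}$.
\item[II.] For $1\leq j\leq k$, we have $T_j^+T_j^-=f_j+T_{j-1}T_{j+1}$.
\item[III.] There is a sign $\sigma$ such that $T_k(v)=\sigma\phi(v+\pi/2)$ and $T_{k-1}(v)=\sigma T_1(v+\pi/2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $x_i=v+(i-j/2)\la$. By \eqref{hier}, $T_j(v)\prod_{i=1}^{j-1}\phi(x_i)$ is a tridiagonal determinant of size $j$. Its diagonal entries are $T_1(x_i-\la/2)$, and its $(i,i+1)$ and $(i+1,i)$ entries have product $f_1(x_i)$. This gives the multipliers of $T_j$. Reversing the order of rows and columns gives the symmetry in Part I. Part II is the Desnanot--Jacobi identity for this determinant.

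Let $\chi(v)=\phi(v+\pi/2)$. Part II for $j=k$ reads $T_k^+T_k^-=\chi^+\chi^-$. If $T_k(z)=0$ and $\chi(z)\neq0$, then $\chi(z+\la)=\chi(z-\la)=0$. This is impossible, since $2\la$ is not a lattice point. So all $N$ zeros of $T_k$ on the torus lie at $\pi/2$, and $T_k=\pm\chi$. The last assertion is \eqref{hier} for $j=k$.
\end{proof}

Set $Y_0=Y_k=0$ and $Y_j=T_{j-1}T_{j+1}/f_j$ for $1\leq j\leq k-1$. These are elliptic functions. For $1\leq j\leq k-1$, the function $f_j$ has no zeros in $|\Re v|<\la$, so $Y_j$ is holomorphic there. Since $f_j^+f_j^-=f_{j-1}f_{j+1}$, we have
\begin{equation}\label{Y}
T_j^+T_j^-=f_j\,(1+Y_j),\qquad Y_j^+Y_j^-=(1+Y_{j-1})(1+Y_{j+1}).
\end{equation}
On the imaginary axis the first relation becomes
\begin{equation}\label{axis}
1+Y_j(iy)=\left|\frac{T_j(\la/2+iy)}{\phi((j+1)\la/2+iy)}\right|^2 .
\end{equation}

\section{Zeros of eigenvalues}\label{sec-zeros}

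\subsection{A bound for all eigenvalues}

\begin{proposition}\label{apriori}
For every eigenvalue and $1\leq j\leq k-1$, we have $|Y_j(v)|\leq r^2$ in the strip $|\Re v|\leq\la/2$, and $1+Y_j(iy)\leq r^2$ for $y\in\R$.
\end{proposition}

\begin{proof}
For $0\leq j\leq k$ let
\[
M_j=\max_{y\in\R}\left|\frac{T_j(\la/2+iy)}{\phi((j+1)\la/2+iy)}\right|.
\]
The denominator does not vanish and the modulus is periodic, so $M_j$ is finite. By Corollary \ref{cor-T}, $M_0=M_k=1$. We have
\[
|f_j(\la/2+iy)|=|\phi(j\la/2+iy)\,\phi((j+2)\la/2+iy)|.
\]
Hence $|Y_j|\leq M_{j-1}M_{j+1}$ on the line $\Re v=\la/2$, and by symmetry on $\Re v=-\la/2$. Since $Y_j$ is periodic, the same bound holds between the lines. Now \eqref{axis} gives
\[
M_j^2\leq1+M_{j-1}M_{j+1}.
\]

The positive numbers $d_j=\sin((j+1)\la)/\sin\la$ satisfy $d_j^2=1+d_{j-1}d_{j+1}$ and $d_0=d_k=1$. Suppose that $\alpha=\max_jM_j/d_j>1$. The maximum is attained at an index $0<j<k$, and there $\alpha^2d_j^2\leq1+\alpha^2d_{j-1}d_{j+1}$. This says $\alpha^2\leq1$, a contradiction. Thus $M_j\leq d_j\leq r$ for all $j$.
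\end{proof}

\subsection{Strips without zeros}\label{sec-strips}
Fix $t_0\in(0,1)$ and assume that $t_0\leq|t|<1$. Then $L$ is bounded. Below, the constants in $O(e^{-cN})$ and the meaning of ``$N$ large'' depend on $r$ and $t_0$, and on $\eps$ if it occurs. They are uniform in $t$ and in the eigenvalue.

Let $m_j$ be the number of zeros of $T_j$ in $|\Re v|<\la/8$. We have $m_0=N$. We write $m=m_1$.

\begin{lemma}\label{blaschke}
For each $\eps>0$ there is $c>0$ such that $|Y_j(v)|\leq r^2e^{-cm_{j-1}}$ for $|\Re v|\leq\la/2-\eps$ and $1\leq j\leq k-1$.
\end{lemma}

\begin{proof}
Given $v$, choose representatives $z_1,z_2,\dots$ of the $m_{j-1}$ zeros with $|\Im(z_i-v)|\leq L/2$. They are zeros of $Y_j$. By Proposition \ref{apriori} and the Schwarz lemma for the strip $|\Re v|<\la/2$,
\[
|Y_j(v)|\leq r^2\prod_i\left|\frac{\sin(\pi(v-z_i)/2\la)}{\cos(\pi(v+\bar z_i)/2\la)}\right|.
\]
Up to a common vertical translation, the pairs $(v,z_i)$ range over a fixed compact set of pairs of interior points. So each factor is at most $e^{-c}$.
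\end{proof}

Say that $Y_j$ is \emph{small} if $|Y_j|\leq1/4$ for $|\Re v|\leq3\la/8$. In that case \eqref{Y} shows that
\begin{equation}\label{free}
T_j(v)\neq0\qquad\text{for}\quad\la/8\leq|\Re v|\leq7\la/8 .
\end{equation}
This also holds for $j=0$. Since $m_0=N$, we get the following.

\begin{corollary}\label{cor-Y1}
Let $\eps>0$ and let $N$ be large. For every eigenvalue, $Y_1=O(e^{-cN})$ in $|\Re v|\leq\la/2-\eps$, and $T_1$ has no zeros in $\eps\leq|\Re v|\leq\la-\eps$.
\end{corollary}

\subsection{Eigenvalues with many central zeros}

\begin{proposition}\label{many}
Let $N$ be large and
\begin{equation}\label{big-m}
m\geq N\Bigl(1-\frac1k-\frac1{2k^2}\Bigr).
\end{equation}
Then all $Y_j$ are $O(e^{-cN})$ in $|\Re v|\leq3\la/8$. Moreover, for $\eps>0$ and $N$ large, $T_1$ has no zeros in $\la+\eps\leq|\Re v|\leq5\la/4$.
\end{proposition}

\begin{proof}
Let $1\leq j\leq k-2$, and suppose that $Y_{j-1},Y_j,Y_{j+1}$ are small. We claim that
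\begin{equation}\label{convex}
m_{j-1}+m_{j+1}\geq2m_j .
\end{equation}
On the line $\Re v=3\la/4$, the relation
\begin{equation}\label{large}
Y_j(v)\,Y_j(v-\la)=(1+Y_{j-1}(v-\la/2))\,(1+Y_{j+1}(v-\la/2))
\end{equation}
gives $|Y_j(v)|\geq9/4$. The same holds on $\Re v=-3\la/4$. By Rouch\'e's theorem on the cylinder, $Y_j$ and $1+Y_j$ have equally many zeros between these lines. By \eqref{free}, $Y_j$ has $m_{j-1}+m_{j+1}$ zeros there. By \eqref{Y}, $1+Y_j$ has at least $2m_j$. This proves the claim.

Now suppose that $m_0,\dots,m_j\geq N/2k$, as is the case for $j=1$. By Lemma \ref{blaschke}, $Y_1,\dots,Y_{j+1}$ are small. So $m_0,\dots,m_{j+1}$ is a convex sequence, and
\[
m_{j+1}\geq N-(k-1)(N-m)\geq N/2k .
\]
By induction $m_j\geq N/2k$ for all $j\leq k-1$, and Lemma \ref{blaschke} gives the first assertion.

For $\la/2+\eps\leq\Re v\leq3\la/4$, formula \eqref{large} with $j=1$ and Corollary \ref{cor-Y1} give $|Y_1(v)|>1$. Hence $T_1(v+\la/2)\neq0$. The second assertion follows by symmetry.
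\end{proof}

\section{Counting eigenvalues}\label{sec-count}

\subsection{Statement of the result}
A site $i$ of a row is \emph{straight} if $a_{i-1}\neq a_{i+1}$. Otherwise it is a \emph{turn with base} $a=a_{i-1}=a_{i+1}$. A turn is \emph{outward}, \emph{inward} or \emph{free} according as $(a_i-a)(a-r/2)$ is positive, negative or zero. Free turns occur only for even $r$.

At a free turn $i$, let $F_i$ be the operator which replaces $a_i$ by $r-a_i$. It changes neither the set of free turns nor the set of outward turns, and the operators $F_i$ commute. Define an operator $\mathbf m$ by its action on rows:
\begin{align*}
\mathbf m&=\#\{\text{straight sites}\},&& t>0,\\
\mathbf m&=N-2\,\#\{\text{outward turns}\}-\sum_{i\ \mathrm{free}}(1+F_i),&& t<0 .
\end{align*}

\begin{thm}\label{count}
Let $N$ be large and $t_0\leq|t|<1$. The multiset of the numbers $m$, taken over all eigenvalues, is the spectrum of $\mathbf m$.
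\end{thm}

\subsection{Proof of Theorem \ref{count}}
By Corollary \ref{cor-Y1}, no zero of any $T_1$ lies on $|\Re v|=\la/8$. So the multiset depends only on the sign of $t$. We fix $N$ and let $\dl\to0$.

\begin{lemma}
Uniformly in the eigenvalue, $\dl\,\Lambda'(0)/\Lambda(0)=N\la-\ell m+o(1)$.
\end{lemma}

\begin{proof}
The function $U=\dl\log|\tilde T_1|$ is harmonic in $-7\la/8<\Re v<-\la/8$. By \eqref{gauss} it is bounded above uniformly in $\dl$, and $U(-\la/2)=N\la^2/4$. By Harnack's theorem, any sequence of such functions with $\dl\to0$ has a subsequence converging locally uniformly with derivatives. The periods $L$ tend to zero, so the limit depends only on $x=\Re v$.

Hence $\partial_xU(-\la/2)$ differs by $o(1)$ from its vertical mean. By \eqref{jensen} this mean is $-\pi\dl m/L=-\ell m$. On the other hand $\partial_xU(-\la/2)=\dl\Re(\Lambda'(0)/\Lambda(0))-N\la$. The quotient is real, since the matrix $H$ below is real and symmetric.
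\end{proof}

It remains to show that $H=T'(0)T(0)^{-1}$ satisfies $\dl H\to N\la-\ell\mathbf m$. The operator $H$ is a sum over sites. A straight site contributes the diagonal term $-h'(\la)/h(\la)$. A turn $(a,a\pm1,a)$ contributes the diagonal term $\pm h'(a\la)/h(a\la)$. It also contributes the flip to $(a,a\mp1,a)$, when that is allowed, with coefficient
\[
\frac{h'(0)\sqrt{h(a\la-\la)h(a\la+\la)}}{h(\la)\,h(a\la)} .
\]
We have
\[
\frac{E(a\la-\la)+E(a\la+\la)}2-E(a\la)-E(\la)
=-\ell\min\{\la,\operatorname{dist}(a\la,\ell\Z)\}.
\]
So $\dl$ times the coefficient tends to zero, unless $t<0$ and $a=r/2$. In that case it tends to $\ell$.

Let $t>0$. Then $\dl h'(a\la)/h(a\la)\to\pi-2a\la$. A row with $P$ local maxima has $P$ local minima and $s=N-2P$ straight sites. The sum of the bases of the maxima minus the sum of the bases of the minima is $N/2-2P$. The diagonal entry of $\dl H$ therefore tends to
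\[
-s(\pi-2\la)-2\la(N/2-2P)=N\la-\pi s .
\]

Let $t<0$. Then $\dl h'(a\la)/h(a\la)\to\pi-2a\la+\ell\operatorname{sgn}(a-r/2)$. Compared with the previous case, each straight site and each outward turn adds $\ell$, and each inward turn adds $-\ell$. Since $\pi=2\ell$, the limit of $\dl H$ is
\[
N\la-\ell\Bigl(s+\#\{\text{inward}\}-\#\{\text{outward}\}-\sum_{i\ \mathrm{free}}F_i\Bigr)=N\la-\ell\mathbf m .
\]
Theorem \ref{count} is proved. \qed

\subsection{The extreme values of $m$}

\begin{corollary}\label{extreme}
Let $N$ be large.
\begin{enumerate}
\item[I.] For $t<0$, exactly $2$ eigenvalues have $m=N$.
\item[II.] For $t>0$, the largest value of $m$ is $N-2\lceil N/2k\rceil$. If $2k$ divides $N$, it is attained exactly $2k$ times.
\item[III.] For $t>0$, exactly $2k$ eigenvalues have $m=0$.
\item[IV.] For $t<0$, exactly $2r-6$ eigenvalues have $m=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
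I. A row without outward turns has $|a_i-r/2|\leq1$ for all $i$. For odd $r$ there are two such rows. For even $r$, one sublattice has height $r/2$ and the other consists of free turns. For each choice of the sublattice, the conditions $F_i=-1$ leave one vector.

II. A monotone part of a row has at most $k$ steps, so $P\geq N/2k$. The value $P=\lceil N/2k\rceil$ is attained by concatenating excursions from height $1$. If $P=N/2k$, the row is one of the $2k$ translates of the zigzag between the heights $1$ and $r-1$.

III. The rows without straight sites are those alternating between two adjacent heights.

IV. Outward and free turns are strict local maxima of $|a_i-r/2|$, so no two are adjacent. Thus $m=0$ means that they fill one sublattice and that all $F_i=1$. The other sublattice then has a constant height $a$ with $2\leq a\leq r-2$. The height $a$ and the choice of the sublattice determine one vector.
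\end{proof}

\section{Free energy and ground states}\label{sec-free}

\subsection{Factorization of eigenvalues}
For an eigenvalue $\Lambda$ set
\[
G(u)=\log|\Lambda(u)|-NK(u),\qquad u\in S .
\]
The harmonic function $K(u)+\Re u^2/\dl$ has periodic boundary values and polynomial growth, so it is periodic. Thus $G$ is subharmonic with period $iL$.

By \eqref{axis}, $2G(iy)=\log(1+Y_1(iy))$. On the other boundary line,
\[
2G(\mu+iy)=
\begin{cases}
\log(1+Y_1(iy+i\dl))&\text{in regime I},\\
\log(1+Y_{k-1}(iy))&\text{in regime II},\\
\log(1+Y_1(iy))&\text{in regimes III, IV}.
\end{cases}
\]
In regime I we used the shift by $\tau$. In regime II we used Part III of Corollary \ref{cor-T} and the equality $|\mu|=k\la/2$. Proposition \ref{apriori} and the maximum principle give, for every eigenvalue,
\begin{equation}\label{upper}
G\leq\log r\quad\text{on } S.
\end{equation}

The Green function of $S$ is
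\begin{equation}\label{green}
g_S(u,z)=\frac12\log
\frac{\cosh(\pi\Im(u-z)/\mu)-\cos(\pi\Re(u+z)/\mu)}
{\cosh(\pi\Im(u-z)/\mu)-\cos(\pi\Re(u-z)/\mu)} ,
\end{equation}
and that of the cylinder $S/iL\Z$ is $g(u,z)=\sum_{l\in\Z}g_S(u,z+ilL)$.

In regime II call an eigenvalue \emph{regular} if it satisfies \eqref{big-m}. In the other regimes call every eigenvalue regular. Let $N$ be large, let $\Lambda$ be regular, and let $z_1,\dots,z_n$ be its zeros in $S$. By Corollary \ref{cor-Y1} and Proposition \ref{many}, the boundary values of $G$ are $O(e^{-cN})$. Hence
\begin{equation}\label{factor}
G(u)=-\sum_{i=1}^ng(u,z_i)+O(e^{-cN}),\qquad
\operatorname{dist}(z_i,\partial S)\geq\frac{3\la}8 .
\end{equation}
The inequality is \eqref{free} for $T_1$ and, in regime II, for $T_{k-1}$.

In regimes III and IV we have $n=m$. In regime I the strip $\mu\leq\Re u<\la$ has width $\ell$, so $n=N-m$.

\subsection{Regime II}
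Fix $t>0$ and set $D=N(k-1)/k-m$. By Corollary \ref{extreme}, $D$ is a non-negative element of $\frac1k\Z$.

\begin{lemma}\label{II}
Let $N$ be large.
\begin{enumerate}
\item[I.] A regular eigenvalue has $n=0$ if and only if $D=0$. If $D\leq2$, then $n$ is bounded independently of $N$.
\item[II.] For a fixed interior point $u$ of $S$, we have $G(u)\to-\infty$ as $N\to\infty$, uniformly over the non-regular eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J(x)$ be the mean of $G$ on $\Re u=-x$, where $0\leq x\leq|\mu|$. It is piecewise linear, and each zero increases its slope by $2\pi/\dl$. Write
\[
G(u)=\log|\tilde T_1(u-\la/2)|-N\bigl(K(u)+\Re(u-\la/2)^2/\dl\bigr).
\]
The mean of the first term has slope $\pi m/\dl$ for $0\leq x\leq 3\la/8$. The mean of the expression in parentheses is linear in $x$. By \eqref{jensen}, the mean of $\log|h(x+iy)|-y^2/\dl$ equals $x(\pi-x)/\dl$ plus a constant for $0\leq x\leq\pi$. So this linear function increases from $x=0$ to $x=|\mu|$ by
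\[
\frac1\dl\Bigl(\frac{\pi^2}4-\la^2+\frac{(\pi-\la)^2}4-\la(\pi-\la)-\frac{\la^2}4\Bigr)
=\frac\pi\dl\,\frac{k-1}k\,|\mu| .
\]
Thus $J$ has slope $-\pi D/\dl$ on $[0,3\la/8]$.

For a regular eigenvalue, $J(0)$ and $J(|\mu|)$ are $O(e^{-cN})$. Hence
\[
2\sum_{i=1}^n(\Re z_i-\mu)=D|\mu|+O(e^{-cN}).
\]
Each summand is at least $3\la/8$, and Part I follows.

For a non-regular eigenvalue, $D>N/2k^2$. The function $\log r-G$ is non-negative and superharmonic, and it is harmonic in $-3\la/8<\Re u<0$. Its mean on $\Re u=-\la/4$ is at least $\pi\la D/4\dl$. By Harnack's inequality it is at least $c'N$ on that whole line, with $c'>0$. The minimum principle on the two sides of the line gives Part II.
\end{proof}

\subsection{Proof of Theorem \ref{thm-2}}
Take $t_0=|t|$. By Corollary \ref{extreme} and Lemma \ref{II}, exactly $d$ regular eigenvalues have $n=0$. For them $G=O(e^{-cN})$. The non-regular eigenvalues are covered by Part II of Lemma \ref{II}.

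Any other eigenvalue has a zero $z$ as in \eqref{factor}. Formula \eqref{green} gives
\[
g(u,z)\geq g_S(u,z)\geq2c_0\,e^{-\pi|\Im z|/|\mu|},
\]
with $c_0>0$ depending only on $r$ and $u$. We can choose the zero so that $|\Im z|\leq L/2$. In regime I, the symmetry $v\mapsto-\bar v$ and the shift by $\tau-\pi$ show that the zeros are invariant under
\begin{equation}\label{star}
z\mapsto z^*=\mu-\bar z+i\dl .
\end{equation}
So in that regime we can choose it with $|\Im z|\leq\dl/2$. In each of the four regimes the exponential is then at least $|t|^\nu$. The Theorem follows from \eqref{factor}. \qed

\subsection{Proof of Theorem \ref{thm-1}}
The functions $N^{-1}\log\Lambda_{\max}$ are equicontinuous in $(u,t)$ for $0<|u|<\la$, $|t|<1$. Indeed, after the conjugation of Section \ref{sec-tm}, every nonzero matrix entry is a product of $N$ positive continuous functions from a fixed finite list, and the spectral radius is monotone in the entries.

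Let $t\neq0$. The upper bound is \eqref{upper}. In regimes I, III, IV the lower bound follows from Theorem \ref{thm-2}. In regime II, for every large even $N$ there is an eigenvalue with $D<2$. It has a bounded number of zeros in $S$. So for any $\eps>0$ there is a real $u'$ with $|u'-u|<\eps$ whose distance from these zeros is bounded below independently of $N$. Then $G(u')$ is bounded by \eqref{factor}, and equicontinuity gives the lower bound at $u$.

Finally let $x=\la$ or $x=\mu$. Since $e^{2ix}\notin\R$, the product defining $h$ gives $\bigl|\log|h(x+iy)|\bigr|\leq C(1+y^2)$ uniformly for $|t|\leq1/2$. By \eqref{K}, $K$ is continuous at $t=0$. The critical case follows by equicontinuity. \qed

\section{The gap in regime I}\label{sec-gap}

In this section $r\geq5$, $-1<t\leq-t_0$ and $N$ is large. Thus $L=2\dl$ and $|\mu|\geq3\la/2$. The involution \eqref{star} has no fixed points modulo $iL$, so the zeros in $S$ split into pairs $z,z^*$. A pair contributes to $-G(u)$ the term
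\[
\Phi(u,z)=g(u,z)+g(u,z^*).
\]
By \eqref{green}, the number $\gamma$ in \eqref{gamma} is $\min_y\Phi(u,-\la/2+iy)$. The main task is to show that eigenvalues with a single pair of zeros exist near every point of this line.

\subsection{Light eigenvalues}
Call an eigenvalue \emph{light} if $n=2$ and one of its zeros has $\Re z>-3\la/4$. An eigenvalue with $n=2$ has $m=N-2$. By Proposition \ref{many}, it has no zeros in $-3\la/4\leq\Re u\leq-5\la/8$. Thus a light eigenvalue has no zeros in
\begin{equation}\label{middle}
\mu+5\la/8\leq\Re u\leq-5\la/8 ,
\end{equation}
and it has one zero on each side of this strip.

The diagonal matrix $(-1)^{a_1}$ anticommutes with $T(u)$. So the two eigenvalues with $n=0$ are of the form $\pm\Lambda_0$. For a light $\Lambda$, consider $R=\pm\Lambda/\Lambda_0$. This function is holomorphic and $iL$-periodic on $S$, and $R(u^*)=\overline{R(u)}$.

On the middle line $\Re u=\mu/2$ the last relation reads $R(u+i\dl)=\overline{R(u)}$. Hence $R$ has winding number zero along this line, and the mean of a continuous branch of $\arg R$ lies in $\pi\Z$. We choose the sign of $R$ so that the mean lies in $2\pi\Z$. The $N$-th root of unity $R(0)$ will be called the \emph{label} of $\Lambda$.

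The lines $\Re u=0,\,-3\la/4,\,\mu$ carry no zeros of eigenvalues with $n=2$. Therefore the multiset of labels of light eigenvalues is independent of $t\in(-1,-t_0]$. So is the number $\Lambda_0(0)^2$.

\begin{proposition}\label{labels}
Every $N$-th root of unity, with at most four exceptions, is the label of a light eigenvalue.
\end{proposition}

\subsection{Proof of Proposition \ref{labels}}
Let $\eta^N=1$ and $\zeta=\eta^2\Lambda_0(0)^2$. We exclude the values of $\eta$ for which $\eta^2=1$ or $\zeta=1$. Fix $N$ and let $\dl\to0$. Set
\[
u_0=-\frac{3\la}4,\qquad q=e^{-\ell\la/\dl},\qquad
\Pi=\frac2N\sum_{j=1}^{N/2}\zeta^{-j}\,T(0)^{2j},
\]
and consider the normal operator
\[
X=\frac{\Lambda_0(0)}{\Lambda_0(u_0)}\,T(u_0)\,T(0)^{-1}\,\Pi .
\]
The projection $\Pi$ selects the eigenvalues with $\Lambda(0)^2=\zeta$. They have $n\geq2$, and the light ones among them have labels $\pm\eta$.

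\begin{lemma}\label{spec-X}
The non-light eigenvalues give eigenvalues of $X$ of modulus at most $q^{3/2-o(1)}$. A light eigenvalue with label $\pm\eta$ gives an eigenvalue of $X$ of modulus at most $q^{3/4-o(1)}$, whose argument tends to that of $\pm\eta^{-1}$.
\end{lemma}

\begin{proof}
Let a pair $z,z^*$ have distance $\rho$ from $\partial S$. The function $g_S(u_0,x+iy)$ is even in $y$ and decreasing in $|y|$. Its integrals in $y$ for $x=\Re z$ and $x=\Re z^*$ add up to $2\pi\min\{\rho,|u_0|\}$, because $|u_0|\leq|\mu|/2$. Comparing sums with integrals, we get
\[
\dl\,\Phi(u_0,z)\geq\pi\min\{\rho,3\la/4\}-o(1).
\]
By \eqref{factor}, every pair contributes a factor at most $q^{3/4-o(1)}$ to $|\Lambda(u_0)/\Lambda_0(u_0)|$. A pair with $\rho\geq3\la/4$ contributes at most $q^{3/2-o(1)}$. This gives the bounds on the moduli.

For a light eigenvalue, the eigenvalue of $X$ is $R(u_0)/R(0)$. In the strip \eqref{middle}, $\log R$ is holomorphic and periodic. Its real part is bounded above and has vertical means $O(1/\dl)$. So the Fourier coefficients of the real part on the boundary of \eqref{middle} are $O(1/\dl)$. The point $u_0$ has distance at least $\la/8$ from this boundary, so the non-constant Fourier modes of $\log R$ are exponentially small at $u_0$. The constant mode can be taken real by the choice of the sign of $R$. Hence $\arg R(u_0)\to0$.
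\end{proof}

Let $p=\lfloor r/2\rfloor$. Start from a row alternating between $p$ and $p+1$. Let $\mathbf a$ be obtained from it by lowering one height $p+1$ to $p-1$. Let $\mathbf b$ be obtained from it by raising one height $p$ to $p+2$. Both are rows, since $r\geq5$.

\begin{lemma}\label{entries}
We have $|\langle\mathbf a|X|\mathbf b\rangle|\asymp q$ and $\langle\mathbf b|X|\mathbf b\rangle=O(q^{3/2})$.
\end{lemma}

\begin{proof}
We apply \eqref{asym} to the weights at $u=u_0$. Write $E(x)=\ell|x|-x^2$, measuring the arguments that contain $a\la$ from $\pi/2$. The quadratic terms contribute $\xi^2-(u_0-\xi)^2$ to a face, with $\xi$ given by \eqref{xi} for the heights shifted by $r/2$. So their sum along a row does not depend on the heights. The remaining terms contribute $\ell|u_0|-\ell\la\omega$, where the \emph{cost} $\omega$ of the face is as follows, with $a$ as in \eqref{weights}:
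\begin{itemize}
\item $\omega=0$ for the first type;
\item $\omega=0$ for the second type if $(a,a\pm1,a)$ is an inward or free turn;
\item $\omega=\min\{3/2,\,2|a-r/2|\}$ for the second type if the turn is outward;
\item $\omega=\min\{1,\,|a-r/2|\}$ for the third type.
\end{itemize}
Thus there is $Z=Z(\dl)>0$ such that a nonzero entry of $T(u_0)$ of total cost $\omega$ has modulus $\asymp Zq^\omega$. For odd $r$, all arguments of $h$ have distance at least $\la/4$ from $\ell\Z$, and the modulus is $Zq^\omega(1+O(q^{1/2}))$. Faces containing only the heights $p,p+1$ have cost zero. Hence $\|T(u_0)\|\asymp Z$. By \eqref{upper} and \eqref{factor}, also $|\Lambda_0(u_0)|\asymp Z$.

The entry $\langle\mathbf a|X|\mathbf b\rangle$ is a sum over the $N/2$ odd translates of $\mathbf b$, with coefficients proportional to $\zeta^{-j}$. For one translate the raised site lies above the lowered site, and the entry of $T(u_0)$ is zero. For all other translates these two sites have no common face, so the entries are equal. Their cost is $|p-r/2|+|p+1-r/2|=1$. Since $\sum_j\zeta^{-j}=0$, the first assertion follows.

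In $\langle\mathbf b|X|\mathbf b\rangle$, all entries of $T(u_0)$ that occur are positive. For one translate, the two raised sites lie in a common face of the second type with $a=p+1$. For every other translate there are two faces of the third type with $a=p+1$. All remaining faces have cost zero. If $r$ is even, the total costs are $3/2$ and $2$. If $r$ is odd, every total cost is $1$, and the leading terms cancel in the sum over $j$. In both cases we get $O(q^{3/2})$.
\end{proof}

Suppose that $\eta$ is not a label. By Lemma \ref{spec-X}, $-\eta X=B+B'$, where $\|B'\|\leq q^{3/2-o(1)}$, $\|B\|\leq q^{3/4-o(1)}$, and $B$ is normal with spectrum in the sector $|\arg|\leq\pi/4$. The Cauchy--Schwarz inequality gives
\[
|\langle\mathbf a|B|\mathbf b\rangle|^2\leq
\|B\|\,\langle\mathbf b|(B^*B)^{1/2}|\mathbf b\rangle\leq
\sqrt2\,\|B\|\,|\langle\mathbf b|B|\mathbf b\rangle| .
\]
By Lemma \ref{entries}, the left side is of order $q^2$, and the right side is at most $q^{9/4-o(1)}$. This contradiction proves the Proposition. \qed

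\subsection{Proof of Theorem \ref{thm-3}}
Now $t$ is fixed and $N\to\infty$.

We first bound the gap from below. Let $\eps>0$. By Corollary \ref{cor-Y1} and \eqref{star}, for large $N$ all zeros in $S$ have distance at least $\la/2-\eps$ from $\partial S$. The function $z\mapsto\Phi(u,z)$ is superharmonic, periodic and invariant under \eqref{star}. So its minimum over this region is attained on the line $\Re z=-\la/2+\eps$. Apply \eqref{factor} and let $\eps\to0$. We find that the lower limit of the gap is at least $\gamma$.

For the upper bound, consider any sequence of light eigenvalues with $N\to\infty$. Let $R_N$ be the associated functions and $z_N$ their zeros with $\Re z_N>-3\la/4$. By Corollary \ref{cor-Y1} and Proposition \ref{many}, $\Re z_N\to-\la/2$. By \eqref{factor},
\[
\log|R_N(w)|=-\Phi(w,z_N)+O(e^{-cN}),\qquad w\in S .
\]
The first relation in \eqref{Y} gives $R_N(w)\overline{R_N(-\bar w)}=1+O(e^{-cN})$ for $|\Re w|\leq\la/4$. So the $R_N$ are uniformly bounded near the line $\Re w=0$, and by \eqref{star} in a neighborhood of all of $S$.

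Pass to a subsequence along which $z_N\to-\la/2+iy$ and $R_N$ converges. Write the limit as $\psi(w-iy)$. Then $\psi$ is $iL$-periodic, has modulus $1$ on $\partial S$, and has exactly the zeros $-\la/2$ and $(-\la/2)^*$ in $S$. On the middle line it has winding number zero and mean argument zero. These properties determine $\psi$, since a quotient of two such functions is constant. So $\psi$ does not depend on the sequence.

We have $|\psi|<1$ inside $S$. Hence the argument of $\psi$ is strictly monotone on the imaginary axis. Exactly one zero lies between this axis and the middle line, so $y\mapsto\psi(-iy)$ is a homeomorphism from $\R/L\Z$ onto the unit circle.

Let $y_0$ minimize $\Phi(u,-\la/2+iy)$. By Proposition \ref{labels}, there are light eigenvalues whose labels $R_N(0)$ converge to $\psi(-iy_0)$. By the above, their zeros $z_N$ converge to $-\la/2+iy_0$ modulo $iL$. For these eigenvalues $G(u)\to-\gamma$. So the upper limit of the gap is at most $\gamma$.

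Finally, all terms of \eqref{gamma} are positive. The term with index $l$ is asymptotic to $2\sin\theta\sin(\pi/k)\,e^{-|s+l\beta|}$ when $|s+l\beta|$ is large. As $\beta\to\infty$, the minimum is therefore asymptotic to $4\sin\theta\sin(\pi/k)\,e^{-\beta/2}$. Since $e^{-\beta/2}=|t|^{r/(2r-4)}$, the Theorem is proved. \qed

\begin{thebibliography}{DKKMT}

\bibitem[ABF]{ABF} G. E. Andrews, R. J. Baxter and P. J. Forrester, \emph{Eight-vertex SOS model and generalized Rogers--Ramanujan-type identities}, J. Stat. Phys. 35 (1984), 193--266.

\bibitem[B1]{B1} R. J. Baxter, \emph{Hard hexagons: exact solution}, J. Phys. A 13 (1980), L61--L70.

\bibitem[B2]{B2} R. J. Baxter, \emph{The inversion relation method for some two-dimensional exactly solved models in lattice statistics}, J. Stat. Phys. 28 (1982), 1--41.

\bibitem[BP]{BP} R. J. Baxter and P. A. Pearce, \emph{Hard hexagons: interfacial tension and correlation length}, J. Phys. A 15 (1982), 897--910.

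\bibitem[BR1]{BR1} V. V. Bazhanov and N. Yu. Reshetikhin, \emph{Critical RSOS models and conformal field theory}, Int. J. Mod. Phys. A 4 (1989), 115--142.

\bibitem[BR2]{BR2} V. V. Bazhanov and N. Yu. Reshetikhin, \emph{Scattering amplitudes in off-critical models and RSOS integrable models}, Prog. Theor. Phys. Suppl. 102 (1990), 301--318.

\bibitem[DJMO]{DJMO} E. Date, M. Jimbo, T. Miwa and M. Okado, \emph{Fusion of the eight vertex SOS model}, Lett. Math. Phys. 12 (1986), 209--215.

\bibitem[DKKMT]{DKKMT} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. 395 (2022), 1383--1430.

\bibitem[H]{H} D. A. Huse, \emph{Exact exponents for infinitely many new multicritical points}, Phys. Rev. B 30 (1984), 3908--3915.

\bibitem[JKOPS]{JKOPS} M. Jimbo, H. Konno, S. Odake, Y. Pugai and J. Shiraishi, \emph{Free field construction for the ABF models in regime II}, arXiv:math/0001071.

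\bibitem[KP]{KP} A. Kl\"umper and P. A. Pearce, \emph{Conformal weights of RSOS lattice models and their fusion hierarchies}, Physica A 183 (1992), 304--350.

\bibitem[O]{O} L. Onsager, \emph{Crystal statistics. I}, Phys. Rev. 65 (1944), 117--149.

\bibitem[OP]{OP} D. L. O'Brien and P. A. Pearce, \emph{Surface free energies, interfacial tensions and correlation lengths of the ABF models}, arXiv:cond-mat/9607033.

\bibitem[PN]{PN} P. A. Pearce and B. Nienhuis, \emph{Scaling limit of RSOS models and TBA equations}, arXiv:hep-th/9711185.

\bibitem[S]{S} Yu. G. Stroganov, \emph{A new calculation method for partition functions in some lattice models}, Phys. Lett. A 74 (1979), 116--118.

\end{thebibliography}

\end{document}
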